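# Wandering and non-wandering Fatou components near an attracting invariant curve

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the wandering domain problem near an invariant rational curve of a holomorphic map in dimension two, without assuming a skew product structure. If the curve is super-attracting, or more generally strongly attracting, we prove that every Fatou component in its basin is eventually periodic. No assumption is made on the dynamics inside the curve. In particular, regular polynomial endomorphisms of $\mathbb C^2$ have no escaping wandering Fatou components. We also show that attraction alone is not enough: there are endomorphisms of $\mathbb P^2$ with wandering Fatou components in the basin of an attracting invariant line. They can be found arbitrarily close to attracting polynomial skew products with any prescribed multiplier.

**Contents.** 1. Introduction. 2. Preliminaries. 3. Size of bulging Fatou components. 4. Estimate of forward images of boxes. 5. Shadowing by horizontal disks. 6. Proof of the non-wandering domain theorem. 7. Construction of wandering Fatou components.

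## 1. Introduction

Let $P$ be a holomorphic self map of a complex manifold. The **Fatou set** $F(P)$ consists of the points near which the iterates of $P$ form a normal family, and the remaining points form the **Julia set** $J(P)$. The connected components of $F(P)$ are the **Fatou components**. A component is **wandering** if it is not eventually periodic.

Rational maps of $\mathbb P^1$ have no wandering components, by Sullivan's theorem [Su]. This fails in dimension two. The first counterexample, due to Astorg, Buff, Dujardin, Peters and Raissy [ABDPR], is a polynomial skew product
$$P(t,z)=(g(t),f(t,z))$$
with a parabolic invariant fiber; see [ABP] for a further example of this kind. Berger and Biebler [BB] later found Hénon maps with wandering components.

Skew products are also the setting of the known non-wandering theorems that allow arbitrary one-dimensional dynamics. Suppose that $g(0)=0$ and that the degree of $f(t,\cdot)$ does not drop at $t=0$. The fiber $\{t=0\}$ is then invariant, with multiplier $\lambda=g'(0)$.

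**Theorem (Lilov [Li] for $\lambda=0$, Ji [J1]).** *If $|\lambda|$ is smaller than a positive constant depending on $f$, then the basin of the invariant fiber contains no wandering Fatou component.*

For arbitrary $0<|\lambda|<1$, the same conclusion was obtained by Peters and Smit [PS] and by Ji [J2] under hyperbolicity assumptions on the fiber, and by Ji and Shen [JS] for unicritical skew products. Peters and Vivas [PV] showed that a single vertical disk can nevertheless wander. Elliptic fibers are treated by Peters and Raissy [PR] and by Ye [Ye].

All these proofs use the invariant fibration. Dujardin's survey [Du, §3] points to the removal of this structure as a serious challenge, the first case being that of a super-attracting line. The basic example is a **regular polynomial endomorphism** of $\mathbb C^2$, that is, a polynomial map of degree at least two which extends holomorphically to $\mathbb P^2$ (see Bedford and Jonsson [BJ]). Its line at infinity is super-attracting, and the basin of this line is the set of escaping points.

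In this paper we settle the super-attracting case, and we show that the answer changes in the attracting case.

Let $X$ be a complex surface and let $P:X\to X$ be an open holomorphic map. Let $L\subset X$ be a smooth curve isomorphic to $\mathbb P^1$, such that $P(L)=L$ and $p=P|_L$ has degree $d\ge2$. We write $L\cdot L$ for its self-intersection number and $D^\perp P$ for the map induced by $DP$ on its normal bundle. Put
$$\lambda(P,L)=\lim_{n\to\infty}\Big(\sup_L\|D^\perp P^n\|\Big)^{1/n}.$$
The curve is **attracting** if $\lambda(P,L)<1$, and **super-attracting** if $D^\perp P\equiv0$. The **basin** of an attracting curve is the open set of points whose orbits converge to $L$. A Fatou component of $P$ is **bulging** if it contains a Fatou component of $p$.

**Theorem A.** *There is a constant $\lambda_0>0$, depending only on $p$ and $L\cdot L$, with the following property. If $\lambda(P,L)<\lambda_0$, then every Fatou component in the basin of $L$ is mapped by some iterate into a periodic bulging Fatou component. In particular, the basin of a super-attracting curve $L$ contains no wandering Fatou component.*

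**Corollary.** *For a regular polynomial endomorphism of $\mathbb C^2$, every escaping Fatou component is eventually periodic and meets the line at infinity.*

Taking for $X$ the product of a disk with $\mathbb P^1$ recovers the theorem of Lilov and Ji, with a threshold that depends only on $f(0,\cdot)$. In view of [JS], one might expect the smallness assumption to be unnecessary. The next theorem shows that it is necessary.

**Theorem B.** *Let $0<|\lambda|<1$ and $k\ge1$. Assume that $k$ is large enough in terms of $\lambda$, or that $k=1$ and $|\lambda|$ is small enough. Put $h(z)=1+\alpha z+\beta z^2$, and consider the regular polynomial endomorphisms*
$$P_{\alpha,\beta}(t,z)=\Big(\lambda t\,h(z)+t^{9k+1},\ \ \lambda^{-1}z(1-z^k)^9+\lambda t\,h(z)\big(1-(1-z)^4\big)\Big).\tag{1.1}$$
*There are parameters $(\alpha,\beta)$ arbitrarily close to $(0,0)$ for which the line $L=\overline{\{t=0\}}\subset\mathbb P^2$ is attracting and its basin contains infinitely many grand orbits of wandering Fatou components. If $\lambda$ is real, then $\alpha,\beta$ can be taken real, and each of these grand orbits meets $\mathbb R^2$.*

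The map $P_{0,0}$ is an attracting skew product with multiplier $\lambda$. The perturbation does not change the dynamics on $L$, and $\lambda(P_{\alpha,\beta},L)\to|\lambda|$ as $(\alpha,\beta)\to(0,0)$. The case $k=1$ therefore shows that $\lambda_0$ cannot be chosen to depend only on the degree, even for lines in $\mathbb P^2$. The examples in Theorem B are not themselves skew products.

The plan for Theorem A comes from [Li] and [J1]. One shows that the images of a Fatou component contain disks that are large compared with their distance to $L$, and then compares their orbits with orbits of $p$. From [J1] we also take the use of the Denker–Przytycki–Urbański lemma on time intervals of geometrically growing length.

The new difficulty is the first part. Without a fibration, a disk parallel to $L$ can become transverse to $L$ near a critical point, so following one disk gives no lower bound. We follow bidisks in the coordinates $(\log t,z)$ instead. The Jacobian in these coordinates also degenerates near the zeros of $D^\perp P$, whose recurrence we cannot control. However, each such degeneration brings the orbit much closer to $L$, and this gain outweighs the loss.

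Theorem B starts from the idea of Peters and Vivas [PV]: a critical point of high order lands on a saddle with eigenvalues $\lambda$ and $1/\lambda$, and the return times to the critical point double. In a skew product this produces only disks, because $\log t$ is never contracted. We show that a slight dependence of the multiplier on $z$ makes the rescaled return map super-attracting in both directions. As in [CV] and [BB], we obtain a chain of open sets that spend longer and longer near a hyperbolic set. Here only two equations on the parameters have to be solved, and parabolic implosion is not used.

The paper is organized as follows. Section 2 introduces boxes and the one-dimensional estimates. Section 3 shows that the Fatou components of $p$ bulge. Section 4 contains the key estimate, Proposition 4.3, and Section 5 contains the shadowing argument. Theorem A and its corollary are proved in Section 6. Section 7 proves Theorem B and can be read independently of Sections 2–6.

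## 2. Preliminaries

### 2.1. Charts and boxes

In Sections 2–6 we fix a real number $\lambda$ with $\lambda(P,L)<\lambda<1$. Let $\operatorname{dist}$ be the distance of a Hermitian metric on $X$, let $B(x,r)$ denote its balls, and put $\delta(x)=\operatorname{dist}(x,L)$. Let $\sigma$ be the spherical distance on $L$, normalized to have diameter $1$, and let $\|p'\|$ be the spherical derivative. We write $D(w,r)$ for a spherical disk in $L$ or a Euclidean disk in $\mathbb C$.

Let $\ell\ge1$ be the multiplicity of $L$ in the divisor $P^*L$. Thus $L$ is super-attracting exactly when $\ell\ge2$.

A constant is **admissible** if it depends only on $p$, $\ell$ and $L\cdot L$. The letter $C$ denotes constants that may depend on $P$, $\lambda$, the metric and the charts, but not on points or times. Its value may change from line to line.

For some $n_0$ we have $\sup_L\|D^\perp P^{n_0}\|<\lambda^{n_0}$. Hence, for $x$ near $L$,
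$$\delta(P^n(x))\le C\lambda^n\delta(x)\qquad(n\ge0).\tag{2.1}$$
Let $\pi$ be a smooth retraction of a neighborhood of $L$ onto $L$. Since $\pi\circ P=p\circ\pi$ on $L$,
$$\sigma\big(\pi(P(x)),p(\pi(x))\big)\le C\delta(x).\tag{2.2}$$
Let $M\ge\max(8,\ell)$ be an admissible Lipschitz constant for $p$. It will be enlarged once, in Corollary 2.3. Summing the errors (2.2) gives $\sigma(\pi(P^j(x)),p^j(\pi(x)))\le CM^j\delta(x)$. Therefore, for $x$ near $L$ and $w\in L$,
$$\operatorname{dist}(P^j(x),p^j(w))\le CM^j\operatorname{dist}(x,w)\qquad(j\ge0).\tag{2.3}$$

Cover $L$ by finitely many coordinate bidisks $(t,z)$ in which $L=\{t=0\}$. We require that the coordinates extend past the boundary, and that $z|_L$ distorts $\sigma$ by a factor of at most $2$. Fix $\kappa>0$ such that for each $w\in L$ some chart contains $B(w,4\kappa)$, and call one such chart the **chart of $w$**. Charts will be used only at distance at least $\kappa$ from their boundary, so the bounds below are uniform.

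In a pair of charts,
$$P(t,z)=(t^\ell a(t,z),\,f(t,z)),$$
where $f(0,\cdot)$ represents $p$. The functions $a(0,\cdot)$ represent a nonzero section of $p^*\mathcal N\otimes\mathcal N^{-\ell}$, where $\mathcal N$ is the normal bundle. This section has $(d-\ell)\,L\cdot L$ zeros, counted with multiplicity.

The Jacobian determinant of $P$ in the coordinates $(\log t,z)$ is
$$\mathcal J=\ell f_z+\frac{t\,(a_tf_z-a_zf_t)}{a}.\tag{2.4}$$
Both $a$ and $a\mathcal J$ are holomorphic and bounded. Put $H=c_0a^2\mathcal J$, with $c_0>0$ chosen so that $|H|\le1$. Then
$$|a|\ge|H|/C,\qquad|\mathcal J|\ge|H|/C.\tag{2.5}$$
On $L$ we have $H=c_0\ell a^2f_z$. The zeros of $H|_L$ form a finite set $S$ independent of the charts. Their orders are at most the admissible number $\nu=2(d-\ell)L\cdot L+d$. Thus
$$|H(w)|\ge\sigma(w,S)^\nu/C\qquad(w\in L).\tag{2.6}$$

**Definition 2.1.** Consider a chart containing $B(w_0,3\kappa)$, where $w_0=(0,z_0)$. A **box** with base point $w_0$ is a subset of $B(w_0,\kappa)$ of the form
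$$\mathcal Q=\{(t_0e^s,\,z_0+\zeta):|s|<r,\ |\zeta|<r\},\qquad 0<|t_0|<1,\quad 0<r<1.$$
Its **radius** is $r$. Its **depth** $\tau$ and its **thinness** $\theta$ are defined by
$$|t_0|=e^{-\tau},\qquad r=e^{-\theta\tau}.$$

When we say that the depth is large, the threshold may depend on the same data as $C$, but not on the box. In particular it does not depend on $\theta$. The notation $o(\cdot)$ refers to $\tau\to\infty$, with the same uniformity.

### 2.2. The lemma of Denker, Przytycki and Urbański

The next lemma is from [DPU]; see also [J1, Lemma 2.5]. We recall the argument because we apply it to points that need not lie in $J(p)$.

**Lemma 2.2 (Denker, Przytycki, Urbański).** *Let $c\in J(p)$ be a critical point. There is $A\ge1$ such that, for every orbit segment $w_0,\dots,w_{m-1}$ of $p$, there is an index $j_0$ with*
$$\prod_{j\ne j_0}\sigma(w_j,c)\ge A^{-m}.$$

*Proof.* Choose $A\ge 1$ with $\|p'(w)\|\le\frac A8\sigma(w,c)$ on $L$. Put $\epsilon_j=\sigma(w_j,c)$ and $b_j=A\epsilon_j$.

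Let $i<j$ and $\epsilon=\max(\epsilon_i,\epsilon_j)$. Then $\epsilon>0$, since $c$ is not periodic. Suppose that $\epsilon_l\ge\epsilon$ for $i<l<j$. We claim that
$$\Pi_n:=A\epsilon\prod_{i<l<n}b_l\ge1\quad\text{for some }n\in(i,j].\tag{2.7}$$
If not, induction on $n$ shows that $p^{n-i}(D(c,2\epsilon))\subset\overline D(w_n,\Pi_n\epsilon)$ for $i<n\le j$. For $n=j$ this closed disk lies in $D(c,2\epsilon)$ and is not the whole sphere. Montel's theorem then gives $c\in F(p)$, a contradiction.

We deduce two statements by induction on $i'-i$.

(a) If the minimum of $\epsilon_l$ on $[i,i']$ is attained at $i'$, then $\prod_{i\le l<i'}b_l\ge1$. Indeed, apply (2.7) with the first $j>i$ such that $\epsilon_j\le\epsilon_i$, and apply the induction hypothesis on $[n,i']$.

(b) If the minimum is attained at $i$, then $\prod_{i<l\le i'}b_l\ge1$. Indeed, apply (2.7) with $j$ minimizing $\epsilon_j$ on $(i,i']$. Then use (a) on $[n,j]$ and the induction hypothesis on $[j,i']$.

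Finally, take $j_0$ minimizing $\epsilon_j$ on $[0,m-1]$, and apply (a) and (b) on its two sides. ∎

Fix a neighborhood $V$ of $J(p)$ in $L$, depending only on $p$, whose closure contains no critical point lying in $F(p)$. Put $N=d^{2d-2}$.

**Corollary 2.3.** *After enlarging the admissible constant $M$, the following holds for every orbit segment $w_0,\dots,w_m$ in $V$.*

1. *There is a set $E\subset\{0,\dots,m-1\}$ with at most $2d-2$ elements such that*
$$\prod_{0\le j<m,\ j\notin E}\min(1,\|p'(w_j)\|)\ge M^{-m}.$$
2. *For $0<r\le1$, the component of $p^{-m}(D(w_m,M^{-m}r^N))$ containing $w_0$ lies in $D(w_0,r)$. In particular, $p^m(D(w_0,r))\supset D(w_m,M^{-m}r^N)$.*

*Proof.* On $V$, the function $\min(1,\|p'\|)$ is at least a constant times $\prod_c\sigma(\cdot,c)^{d-1}$, where $c$ runs over the critical points in $J(p)$. So (1) follows from Lemma 2.2, with some constant $M_1$ in place of $M$.

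For (2), we use the following one-step estimate. There is $c_1=c_1(p)\in(0,1)$ such that, for $w\in L$ and $0<r\le1$, the component containing $w$ of
$$p^{-1}\Big(D\big(p(w),\,c_1\max(\|p'(w)\|r,\ r^d)\big)\Big)$$
lies in $D(w,r)$. By compactness it suffices to check this for the local models $z\mapsto z^n$, $1\le n\le d$. If $r\le4|w|$, the disk lies in $D(w^n,|w|^n/2)$, where the inverse branch has derivative at most $2|w|^{1-n}$. If $r>4|w|$, the whole preimage lies in $D(0,r/2)$. In both cases the estimate holds for small $c_1$.

Put $r_0=r$. Define $r_{j+1}=c_1r_j^d$ for $j\in E$, and $r_{j+1}=c_1\min(1,\|p'(w_j)\|)\,r_j$ otherwise. The pullback of $D(w_{j+1},r_{j+1})$ to $w_j$ lies in $D(w_j,r_j)$, and $r_m\ge(c_1^mM_1^{-m}r)^N$. It is therefore enough to take $M\ge(M_1/c_1)^N$. ∎

Choose $\gamma>0$ so small that (2.1)–(2.3) hold when $\delta(x)<\gamma$, and that every $w\in L$ with $\operatorname{dist}(w,J(p))<2\gamma$ lies in $V$.

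**Definition 2.4.** A set **stays near $J(p)$** if $\operatorname{dist}(P^n(x),J(p))<\gamma$ for all its points $x$ and all $n\ge0$.

## 3. Size of bulging Fatou components

For skew products, bulging is proved in [Li] and [J1] separately for each type of component. We need a quantitative version for general maps.

**Proposition 3.1.** *For every $w\in F(p)$ there is $c>0$ such that*
$$B\big(p^j(w),\,c/(j+1)\big)\subset F(P)\qquad\text{for all }j\ge0.$$
*In particular $F(p)\subset F(P)$, and each of these balls lies in a bulging Fatou component.*

*Proof.* Put $w_n=p^n(w)$. In this proof the constants may depend on $w$. We use two facts from dimension one.

First, $\sigma(w_n,J(p))\ge1/(C(n+1))$. By Sullivan's theorem and the classification of periodic components, this distance is bounded below unless $w$ lies in a parabolic basin. In that case the orbit approaches the cycle along attracting directions, at distance comparable to $n^{-1/s}$ for some integer $s\ge1$. The basin contains a sector around each of these directions [Mi, §10], so the bound follows.

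Second, $J(p)$ is uniformly perfect [MR]. By [BP], the density of the hyperbolic metric of $F(p)$, taken componentwise, is therefore comparable to $1/\sigma(\cdot,J(p))$.

Let $d_{\rm hyp}$ be the hyperbolic distance. By the second fact, $\log\sigma(\cdot,J(p))$ is Lipschitz for $d_{\rm hyp}$. Combining the two facts, we find $c'>0$ such that
$$d_{\rm hyp}(u,u')\le C(n+1)\,\sigma(u,u')\quad\text{if }d_{\rm hyp}(u,w_n)\le1\text{ and }\sigma(u,u')\le\frac{c'}{n+1}.\tag{3.1}$$

Let $x\in B(w_j,c/(j+1))$ and $u_n=\pi(P^n(x))$. By (2.1) and (2.2),
$$\sigma(u_0,w_j)\le\frac{Cc}{j+1},\qquad\sigma(u_{n+1},p(u_n))\le\frac{Cc\,\lambda^n}{j+1}.$$
The map $p$ does not increase $d_{\rm hyp}$, and $(j+n+2)/(j+1)\le n+2$. So if $c$ is small, (3.1) gives by induction
$$d_{\rm hyp}(u_n,w_{j+n})\le Cc\Big(1+\sum_{i<n}(i+2)\lambda^i\Big)\le1.$$
The middle term is $O(c)$, uniformly in $j$ and $n$. For $c$ small, $P^n$ therefore maps $B(w_j,c/(j+1))$ into $B(w_{j+n},\kappa)$ for every $n$. Montel's theorem, applied in the finitely many charts, gives normality. ∎

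## 4. Estimate of forward images of boxes

In this section we show that strong attraction reduces the thinness of a box. We begin with two elementary lemmas.

**Lemma 4.1.** *Let $K\ge1$, and let $R>0$ be small enough in terms of $K$. Let $m\le\log(1/R)$, and let $\phi_0,\dots,\phi_{m-1}$ be holomorphic on $D(0,R)$, with*
$$|\phi_j|\le1,\qquad\max_{|\zeta|\le R^2}|\phi_j(\zeta)|\ge R^K.$$
*Then for every $0<r\le R^2$ there is $\zeta_*\in D(0,r/2)$ such that $|\phi_j(\zeta_*)|\ge r^{7K}$ for all $j$.*

*Proof.* Write $\phi_j=B_j\psi_j$, where $B_j$ is the Blaschke product of the disk $D(0,R)$ formed with the zeros of $\phi_j$ in $D(0,R^{3/2})$. Then $|\psi_j|\le1$.

On $\{|\zeta|\le R^2\}$, the Blaschke factor with zero $\zeta_i$ has modulus between $|\zeta-\zeta_i|$ and $R^{1/3}$. Hence $B_j$ has at most $3K$ factors.

The function $-\log|\psi_j|$ is harmonic and nonnegative on $D(0,R^{3/2})$. It is at most $K\log(1/R)$ at some point of $\{|\zeta|\le R^2\}$. Harnack's inequality gives $|\psi_j|\ge R^{2K}\ge r^K$ on the whole of this smaller disk.

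Altogether we have removed at most $3Km$ zeros. The disks of radius $r^2$ around them have total area less than that of $D(0,r/2)$. At a point $\zeta_*\in D(0,r/2)$ outside these disks, $|\phi_j(\zeta_*)|\ge r^{6K}r^K$. ∎

**Lemma 4.2.** *Let $G$ be a holomorphic map from the ball of radius $\rho$ about $0\in\mathbb C^2$ to $\mathbb C^2$. Suppose that $\|G-G(0)\|\le1$ and $\Theta=|\det DG(0)|>0$. Then the image of $G$ contains the ball of radius $\Theta^2\rho^4/8$ about $G(0)$.*

*Proof.* After rescaling and translating, we may assume $\rho=1$ and $G(0)=0$. Cauchy's estimates give $\|DG(0)\|\le1$, and $\|G(x)-DG(0)x\|\le2\|x\|^2$ for $\|x\|\le1/2$. In particular $\Theta\le 1$, and the smaller singular value of $DG(0)$ is at least $\Theta$. On the sphere $\|x\|=\Theta/4$, the linear part has norm at least $\Theta^2/4$ and the remainder has norm at most $\Theta^2/8$. Rouché's theorem concludes the proof. ∎

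**Proposition 4.3.** *There are admissible constants $\eta>0$ and $K_0>0$ with the following property. Let $\mathcal Q$ be a box of large depth $\tau$ and arbitrary thinness $\theta$ which stays near $J(p)$. Put $m=\lfloor\eta\tau\rfloor$. Then $P^m(\mathcal Q)$ contains a box of depth $Y\tau$ and thinness $\theta'$, where*
$$Y\ge\max\Big(1,\ \eta\log\frac1\lambda\Big),\qquad\theta'\le K_0\,\frac{1+\log Y}{Y}\,(\theta+1).$$

*Proof.* Put
$$K=4N\nu,\qquad\eta=\frac1{2(K+1)\log M},\qquad R=M^{-2m}.$$
Shrink the radius of $\mathcal Q$ to $r=e^{-(\theta+1)\tau}$. Then
$$r\le e^{-\tau}\le R^{K+1}\le M^{-10m}.\tag{4.1}$$

Let $w_0=(0,z_0)$ be the base point, and let $w_j=p^j(w_0)$. At time $0$ we use the chart of the box, and at time $j\ge1$ the chart of $w_j$. Put
$$x(s,\zeta)=(t_0e^s,\,z_0+\zeta),\qquad|s|<1,\quad|\zeta|<R.$$
By (2.3), $\operatorname{dist}(P^j(x(s,\zeta)),w_j)\le CM^mR=o(1)$ for $0\le j\le m$. So all these orbits remain in the chosen charts up to time $m$. Since $x(0,0)$ stays near $J(p)$, the points $w_0,\dots,w_m$ lie in $V$.

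**Step 1: choice of an orbit.** For $0\le j<m$, let $\phi_j(\zeta)=H(P^j(x(0,\zeta)))$.

By Corollary 2.3(2), the set $p^j(D(w_0,R^2/2))$ contains $D(w_j,R^{3N})$. This disk contains a point at distance at least $R^{3N}/C$ from the finite set $S$. So by (2.6) there is $\zeta$ with $|\zeta|\le R^2$ and
$$|H(P^j(0,z_0+\zeta))|\ge R^{3N\nu}/C.$$
By (2.3) and (4.1), replacing $(0,z_0+\zeta)$ by $(t_0,z_0+\zeta)$ changes the left side by at most $CM^me^{-\tau}\le CR^{K+1/2}$. Hence $|\phi_j(\zeta)|\ge R^K$.

Lemma 4.1 now gives a point $y=x(0,\zeta_*)$, with $|\zeta_*|<r/2$, whose orbit $y_j=P^j(y)=(t_j,z_j)$ satisfies $|H(y_j)|\ge r^{7K}$ for all $j<m$. By (2.5),
$$|a(y_j)|\ge r^{8K},\qquad|\mathcal J(y_j)|\ge r^{8K}\qquad(0\le j<m).\tag{4.2}$$
In particular $t_j\ne0$ for $j\le m$. Put $\tau_j=-\log|t_j|$ and $Y=\tau_m/\tau$. By (2.1),
$$\tau_j\ge\tau_i+(j-i)\log(1/\lambda)-C\qquad(i\le j).\tag{4.3}$$
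For large $\tau$, this gives the stated lower bound on $Y$.

**Step 2: the Jacobian along this orbit.** Call an index $j<m$ **singular** if $|a(y_j)|<|t_j|^{1/2}$. For such an index, $\tau_{j+1}\ge\frac32\tau_j$. By (4.3), every later $\tau_{j'}$ is then at least $\frac43\max(\tau_j,\tau)$. So the number of singular indices is at most
$$\frac{\log Y}{\log(4/3)}\le4\log Y.$$

Let $E$ be the set given by Corollary 2.3(1). Suppose that $j\notin E$ is not singular. Since $r\le e^{-\tau}$, (2.3) gives $\operatorname{dist}(y_j,w_j)\le CM^me^{-\tau}$. By (2.4) and (4.1),
$$|\mathcal J(y_j)-\ell f_z(w_j)|\le CM^me^{-\tau}+C|t_j|^{1/2}\le CM^{-5m}.$$
On the other hand, $|f_z(w_j)|\ge\|p'(w_j)\|/4\ge M^{-m}/4$. Therefore $|\mathcal J(y_j)|\ge\|p'(w_j)\|/8$.

By Corollary 2.3(1), the product of $|\mathcal J(y_j)|$ over these indices is at least $(8M)^{-m}\ge r$. For the singular indices and those in $E$ we use (4.2). This gives
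$$\Theta:=\prod_{j<m}|\mathcal J(y_j)|\ge r^{\,1+8K(2d+4\log Y)}.\tag{4.4}$$

**Step 3: a box around $y_m$.** Let $\mathbb B$ be the ball of radius $\rho=r^{8K+2}$ about $(0,\zeta_*)$ in the variables $(s,\zeta)$. Then $x(\mathbb B)\subset\mathcal Q$.

For $j<m$, the function $a\circ P^j\circ x$ is bounded by $C$ on $\{|s|<1,\ |\zeta|<R\}$. By Cauchy's estimates it varies by at most $C\rho/R\le r^{8K+1}$ on $\mathbb B$. By (4.2) it has no zero on $\mathbb B$, and its logarithm stays within $2r$ of its value at the center.

It follows that
$$\log(t\circ P^m\circ x)=\ell^m(\log t_0+s)+\sum_{j<m}\ell^{m-1-j}\log(a\circ P^j\circ x)$$
is well defined on $\mathbb B$, and stays within $3mM^mr=o(1)$ of its value at the center. The function $z\circ P^m\circ x$ also varies by $o(1)$.

We may thus apply Lemma 4.2 to $G=(\log t,z)\circ P^m\circ x$ on $\mathbb B$. By the chain rule, its Jacobian at the center has modulus $\Theta$. So $P^m(\mathcal Q)$ contains the box centered at $y_m$ of radius $\Theta^2\rho^4/16$. By (4.4), this radius is at least $r^{K_0(1+\log Y)}$ for an admissible $K_0$. The depth of this box is $Y\tau$ and $r=e^{-(\theta+1)\tau}$, so the bound on $\theta'$ follows. ∎

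## 5. Shadowing by horizontal disks

We now show that a box of small thinness contains points shadowing a whole disk of orbits of $p$. This plays the role of Step 3 in the proof of [J1, Theorem 6.1].

**Proposition 5.1.** *Assume that $\lambda\le M^{-12N^2}$. Let $\mathcal Q$ be a box of large depth and of thinness at most $1/(4N)$ which stays near $J(p)$. Then there is an open disk $D\subset L$ such that, for every $w\in D$, some $y\in\mathcal Q$ satisfies*
$$\operatorname{dist}(P^n(y),p^n(w))\le\kappa\,2^{-n}\qquad\text{for all }n\ge0.$$

*Proof.* Let $\tau$ be the depth. The box contains the horizontal disk $\Delta=\{t_0\}\times D(z_0,e^{-\tau/(4N)})$. Let $D=\{0\}\times D(z_0,\frac12e^{-\tau/(4N)})$. Fix $w\in D$ and put $w_n=p^n(w)$. Define
$$m_0=\Big\lfloor\frac{\tau}{6N\log M}\Big\rfloor,\qquad m_k=(2N)^km_0,\qquad n_k=\sum_{i<k}m_i,\qquad r_k=M^{-2m_k}.$$
For $k\ge1$ we have $n_k\ge m_k/(2N)$. So (2.1), the choice of $m_0$ and the assumption on $\lambda$ give
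$$\delta(P^{n_k}(y))\le CM^{-6Nm_k}\qquad(y\in\Delta,\ k\ge0).\tag{5.1}$$
Since $r_{k+1}=r_k^{2N}$, we also have
$$4r_{k+1}\le M^{-m_k}(r_k/4)^N.\tag{5.2}$$

Use the chart of the box at time $0$, and the chart of $w_{n_k}$ at time $n_k$ for $k\ge1$. We construct nonempty open sets $S_0\Supset S_1\Supset\cdots$ in $\Delta$ such that $P^{n_k}(S_k)$ lies in the chosen chart and
$$u_k=z\circ P^{n_k}-z(w_{n_k}):\ S_k\longrightarrow D(0,r_k)$$
is a proper holomorphic map. Such a map is onto. We start with $S_0=\{t_0\}\times D(z(w),r_0)$, which lies in $\Delta$ because $r_0\le M^2e^{-\tau/(3N)}$.

Suppose that $S_k$ has been constructed. For $y\in S_k$, let $\hat y\in L$ be the point with the same $z$-coordinate as $P^{n_k}(y)$. By (5.1) and (2.3),
$$\operatorname{dist}(P^{n_k+j}(y),p^j(\hat y))\le CM^{-5Nm_k}=o(r_{k+1})\qquad(0\le j\le m_k).\tag{5.3}$$
Choose $y_*\in S_k$ with $u_k(y_*)=0$, so that $\hat y_*=w_{n_k}$. Since $y_*$ stays near $J(p)$, (5.3) shows that $w_{n_k},\dots,w_{n_{k+1}}$ lie in $V$.

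Let $W$ be the component containing $w_{n_k}$ of the preimage under $p^{m_k}$ of the coordinate disk $\{|z-z(w_{n_{k+1}})|<2r_{k+1}\}$. By (5.2) and Corollary 2.3(2), we have $|z-z(w_{n_k})|<r_k/2$ on $W$. Since $u_k$ is proper, the open set $S'=\{y\in S_k:\hat y\in W\}$ is relatively compact in $S_k$.

By (5.3), $u_{k+1}$ is defined on $\overline{S'}$ and satisfies
$$u_{k+1}(y)=z(p^{m_k}(\hat y))-z(w_{n_{k+1}})+o(r_{k+1}).$$
If $y\in\partial S'$, then $\hat y\in\partial W$, so $|u_{k+1}(y)|>r_{k+1}$. Also $|u_{k+1}(y_*)|<r_{k+1}$. Hence $S_{k+1}=\{y\in S':|u_{k+1}(y)|<r_{k+1}\}$ is nonempty, and $u_{k+1}$ maps it properly to $D(0,r_{k+1})$. This completes the construction.

Take $y\in\bigcap_kS_k$. For $n_k\le n<n_{k+1}$, (2.3) and (5.1) give
$$\operatorname{dist}(P^n(y),w_n)\le CM^{m_k}r_k=CM^{-m_k}.$$
Since $n\le2m_k$ and $M\ge8$, this is at most $C2^{-m_0}2^{-n}\le\kappa2^{-n}$. ∎

## 6. Proof of the non-wandering domain theorem

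*Proof of Theorem A.* Let $\eta$ and $K_0$ be as in Proposition 4.3. Choose an admissible constant $0<\lambda_*\le M^{-12N^2}$ so small that
$$\eta\log\frac1{\lambda_*}\ge2,\qquad K_0\frac{1+\log Y}{Y}\le\frac1{16N}\quad\text{for all }Y\ge\eta\log\frac1{\lambda_*}.\tag{6.1}$$
We prove the conclusion when $\lambda(P,L)<\lambda_*$, taking $\lambda=\lambda_*$ in the previous sections. If $\ell\ge2$, this inequality is automatic, since $\lambda(P,L)=0$. So we may take for $\lambda_0$ the value of $\lambda_*$ for $\ell=1$, which depends only on $p$ and $L\cdot L$.

Since $P$ is open, it maps Fatou components into Fatou components. By Sullivan's theorem, every bulging component is eventually mapped into a periodic bulging component. Suppose, for a contradiction, that $\Omega$ is a Fatou component in the basin of $L$ whose forward images meet no bulging component.

**Step 1: the orbit converges to $J(p)$.** By equicontinuity there is a closed ball $B\subset\Omega$ with $\operatorname{diam}P^n(B)\le\kappa$ for all $n$. The sets $P^n(B)$ converge uniformly to $L$. They avoid the union of the bulging components, which is an open set containing $F(p)$ by Proposition 3.1. Hence they converge uniformly to $J(p)$.

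For large $n$, the set $P^n(B)$ therefore stays near $J(p)$. It has nonempty interior, so it contains a box $\mathcal Q_0$. By increasing $n$, we may take the depth of $\mathcal Q_0$ as large as we wish.

**Step 2: the thinness becomes small.** Apply Proposition 4.3 repeatedly. We obtain boxes $\mathcal Q_i$, each contained in a forward image of $B$ and staying near $J(p)$. By (6.1), their depths and thinnesses satisfy
$$\tau_{i+1}\ge2\tau_i,\qquad\theta_{i+1}\le\frac{\theta_i+1}{16N}.$$
Thus $\theta_i\le1/(4N)$ for large $i$. Fix such an $i$, and fix $n$ with $\mathcal Q_i\subset P^n(B)$.

**Step 3: the shadowed disk lies in $F(p)$.** Let $D$ be the disk given by Proposition 5.1 for $\mathcal Q_i$. For each $j$, every point of $p^j(D)$ is within $\kappa$ of $P^{n+j}(B)$. So $p^j(D)$ has diameter at most $3\kappa$ and lies in one of the finitely many charts. By Montel's theorem, $D\subset F(p)$.

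**Step 4: conclusion.** Take $w\in D$, and a point $y\in\mathcal Q_i$ with $\operatorname{dist}(P^j(y),p^j(w))\le\kappa2^{-j}$ for all $j$. For large $j$, the point $P^j(y)$ lies in the ball $B(p^j(w),c/(j+1))$ of Proposition 3.1. It therefore lies in a bulging component. Since $y\in P^n(\Omega)$, this is a contradiction. ∎

We now apply the theorem to globally defined polynomial maps.

**Theorem 6.1.** *Let $P$ be a regular polynomial endomorphism of $\mathbb C^2$, extended to $\mathbb P^2$. Let $K(P)$ be the set of points of $\mathbb C^2$ with bounded orbit, and let $p$ be the restriction of $P$ to the line at infinity $L_\infty$. Then every Fatou component in $\mathbb P^2\setminus K(P)$ is eventually periodic and contains a Fatou component of $p$. In particular, if $J(p)=L_\infty$, then $F(P)$ is the interior of $K(P)$.*

*Proof.* We have $P^*L_\infty=d\,L_\infty$. So $L_\infty$ is super-attracting and totally invariant, and its basin is $\mathbb P^2\setminus K(P)$.

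Let $\Omega$ be a Fatou component in this basin. An endomorphism of $\mathbb P^2$ maps Fatou components onto Fatou components. By Theorem A, some $P^n(\Omega)$ is therefore periodic and meets $F(p)$. Since $P^{-n}(F(p))=F(p)$, the component $\Omega$ also meets $F(p)$. By Proposition 3.1 it contains a component of $F(p)$. ∎

## 7. Construction of wandering Fatou components

In this section $\lambda$ is a complex number with $0<|\lambda|<1$, and $P=P_{\alpha,\beta}$ is the map (1.1). We write it as
$$P(t,z)=\big(\lambda t\,h(z)+t^d,\ \ p(z)+\lambda t\,h(z)\,b(z)\big),$$
where
$$d=9k+1,\qquad p(z)=\lambda^{-1}z(1-z^k)^9,\qquad b(z)=1-(1-z)^4.$$
The homogeneous part of top degree is $(t^d,-\lambda^{-1}z^d)$, so $P$ is regular. Both axes are invariant, and the origin is a saddle with eigenvalues $\lambda$ and $1/\lambda$. Near $z=1$,
$$p(z)=O(|z-1|^9),\qquad b(z)=1+O(|z-1|^4).\tag{7.1}$$

### 7.1. Passage near the saddle

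Let $\Phi$ be the Poincaré function of $p$ at $0$. It is the entire function with
$$\Phi(0)=0,\qquad\Phi'(0)=1,\qquad\Phi(Z)=p(\Phi(\lambda Z)).$$
Define two more entire functions by
$$A(Z)=\prod_{i\ge1}h(\Phi(\lambda^iZ)),\qquad G(Z)=Z\,A(Z)\,h(\Phi(Z))=Z\prod_{i\ge0}h(\Phi(\lambda^iZ)).$$
The next lemma is the analogue of the Koenigs-type theorem of [PV].

**Lemma 7.1.** *As $n\to\infty$, uniformly for $(u,Z)$ in a compact subset of $\mathbb C^2$ and for $0\le l\le n$,*
$$P^{n-l}(\lambda^nu,\lambda^nZ)=\Big(\lambda^{2n-l}\big(uA(\lambda^lZ)+O(|\lambda|^n)\big),\ \ \Phi(\lambda^lZ)+O(|\lambda|^n)\Big).$$

*Proof.* Put $\Psi(T,W)=(TA(W),\Phi(W))$. This map is tangent to the identity at the origin. Since $A(W)h(\Phi(W))=A(W/\lambda)$ and $b(0)=0$, we have, on compact sets,
$$P\circ\Psi(T,W)=\big(\lambda TA(W/\lambda)+O(T^2),\ \ \Phi(W/\lambda)+O(TW)\big).\tag{7.2}$$
So on a bidisk of small radius $\varrho$,
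$$\Psi^{-1}\circ P\circ\Psi(T,W)=\big(\lambda T(1+O(T)),\ \ \lambda^{-1}W(1+O(T))\big).$$

Let $(T_j,W_j)$ be the orbit of $\Psi^{-1}(\lambda^nu,\lambda^nZ)$ under this map. While it stays in the bidisk, $|T_j|$ decreases geometrically, so $\sum_j|T_j|=O(|\lambda|^n)$. Hence
$$T_j=\lambda^{n+j}u\,(1+O(|\lambda|^n)),\qquad W_j=\lambda^{n-j}Z\,(1+O(|\lambda|^n)).$$
Fix $l_0$ such that $|\lambda^{l_0}Z|<\varrho/2$ on the given compact set. For large $n$, induction on $j$ shows that the orbit stays in the bidisk for $j\le n-l_0$. Applying $\Psi$ proves the lemma for $l\ge l_0$. The remaining cases follow by applying (7.2) at most $l_0$ more times, with $T=O(|\lambda|^{2n})$. ∎

### 7.2. A criterion for wandering

**Proposition 7.2.** *Suppose that some $Z_0\in\mathbb C$ satisfies*
$$\Phi(Z_0)=1,\qquad G(Z_0)=Z_0,\qquad G'(Z_0)=0.\tag{7.3}$$
*Then, for all large $n$, the point $(\lambda^nZ_0,\lambda^nZ_0)$ lies in a wandering Fatou component $\Omega_n$. Every orbit in $\Omega_n$ accumulates at $(0,1)$. The components $\Omega_n$ with $n$ even have pairwise distinct grand orbits.*

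*Proof.* Let $c\in(0,1)$ be a small constant, and put
$$\rho_n=c\,|\lambda|^{2n/5},\qquad\mathcal B_n=\{(\lambda^nu,\lambda^nZ):|Z-Z_0|<\rho_n,\ |u-Z|<\rho_n^2\}.$$
The set $\mathcal B_n$ is open and convex. We take $n$ so large that $|\lambda|^n\le\rho_n^2$. The implied constants below are independent of $c$ and $n$.

**Step 1: $P^{n+1}(\mathcal B_n)\subset\mathcal B_{2n+1}$.** Let $(t_n,z_n)$ be the image under $P^n$ of a point of $\mathcal B_n$. By Lemma 7.1 and (7.3), we have $t_n=O(|\lambda|^{2n})$ and $z_n=1+O(\rho_n)$. Moreover,
$$v:=\lambda^{-2n}t_nh(z_n)=uA(Z)h(\Phi(Z))+O(|\lambda|^n)=G(Z)+O(\rho_n^2)=Z_0+O(\rho_n^2).$$
Write $P(t_n,z_n)=(\lambda^{2n+1}u',\lambda^{2n+1}Z')$. By (7.1),
$$u'=v+\lambda^{-2n-1}t_n^d=v+O(|\lambda|^{2n}),$$
$$Z'=v\,b(z_n)+\lambda^{-2n-1}p(z_n)=v+O(\rho_n^4)+O(|\lambda|^{-2n}\rho_n^9).$$
Since $\rho_n^5\le|\lambda|^{2n}\le\rho_n^4$, all three error terms are $O(\rho_n^4)$. So there is $C_1\ge1$, independent of $c$ and $n$, with
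$$|Z'-Z_0|\le C_1\rho_n^2,\qquad|u'-Z'|\le C_1\rho_n^4.$$
Now $\rho_{2n+1}=c^{-1}|\lambda|^{2/5}\rho_n^2$. The inclusion follows once we fix $c<|\lambda|^{2/5}/C_1$.

**Step 2: $\mathcal B_n\subset F(P)$.** By Step 1, the orbit of $\mathcal B_n$ passes successively through the sets $\mathcal B_{n_i}$, where $n_i=2^i(n+1)-1$. These sets shrink to the origin, so no point of $\mathcal B_n$ escapes to infinity. Since $P$ is regular, its non-escaping set $K(P)$ is compact and invariant. The iterates are thus uniformly bounded on $\mathcal B_n$. Let $\Omega_n$ be the Fatou component containing $\mathcal B_n$.

**Step 3: the components wander.** By Lemma 7.1, uniformly for $x\in\mathcal B_{n_i}$ and $0\le l\le n_i$,
$$P^{n_i-l}(x)=(0,\Phi(\lambda^lZ_0))+O(\rho_{n_i}).$$
For $l\ge1$ we have $\Phi(\lambda^lZ_0)\ne1$, because $p^l$ sends this point to $1$ whereas $p^l(1)=0$. These points tend to $0$, so they are bounded away from $1$.

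Put $s_i(n)=(2^{i+1}-1)(n+1)-1$. These are the times corresponding to $l=0$. We have shown that $P^{s_i(n)}\to(0,1)$ on $\mathcal B_n$, and that at all other large times the orbit of $\mathcal B_n$ avoids a fixed neighborhood of $(0,1)$. By normality and the identity theorem, $P^{s_i(n)}\to(0,1)$ on all of $\Omega_n$.

Suppose that $P^j(\Omega_n)=P^{j'}(\Omega_{n'})$. Then $P^{s_i(n)-j+j'}\to(0,1)$ on $\mathcal B_{n'}$, and the symmetric statement also holds. Hence the sets
$$\{s_i(n)-j:i\ge0\}\quad\text{and}\quad\{s_i(n')-j':i\ge0\}$$
differ by only finitely many elements. Their successive gaps are $2^{i+1}(n+1)$ and $2^{i+1}(n'+1)$.

If $n=n'$, this forces $j=j'$, since the gaps tend to infinity. So $\Omega_n$ is wandering. In general it forces $(n+1)/(n'+1)$ to be a power of $2$. For even $n$ and $n'$, this means $n=n'$. ∎

**Remark 7.3.** For the skew product $P_{0,0}$ we have $G(Z)=Z$. Every $Z_0\in\Phi^{-1}(1)$ then satisfies the first two equations of (7.3), and none satisfies the third. To obtain the third by a small perturbation, we use a very long homoclinic orbit.

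### 7.3. Choice of the parameters

**Proposition 7.4.** *Let $\lambda$ and $k$ be as in Theorem B. There is a sequence $(\alpha_m,\beta_m)\to(0,0)$ of parameters for which (7.3) has a solution $Z_0$. If $\lambda$ is real, then $\alpha_m$, $\beta_m$ and $Z_0$ can be taken real.*

*Proof.* **Step 1: an inverse branch.** There are $R\in(1,2]$ and a branch $q$ of $p^{-1}$ on $D(0,R)$ with $q(0)=0$ and $\sup|q'|<1$. To see this, write the equation $p(q)=z$ as $q(1-q^k)^9=\lambda z$.

- For fixed $\lambda$, choose $R$ with $|\lambda|R<1$. As $k\to\infty$, the maps $w\mapsto w(1-w^k)^9$ converge to the identity locally uniformly on the unit disk. So $q$ exists for large $k$, and $q(z)\to\lambda z$ on a neighborhood of $\overline D(0,R)$.
- For $k=1$, take $R=2$. For small $\lambda$, the branch exists and equals $\lambda z+O(\lambda^2)$ on $D(0,3)$.

Write $q^i$ for the iterates of $q$. For $z\in D(0,R)$ and $|\alpha|,|\beta|<1/10$, put
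$$\Sigma(z)=\sum_{i\ge0}\log h(q^i(z)).$$
This function is holomorphic in $(z,\alpha,\beta)$, and it vanishes when $\alpha=\beta=0$. The Jacobian matrix of $(\alpha,\beta)\mapsto(\Sigma(1),\Sigma'(1))$ at $(0,0)$ is
$$\sum_{i\ge0}\begin{pmatrix}q^i(1)&q^i(1)^2\\ (q^i)'(1)&2\,q^i(1)\,(q^i)'(1)\end{pmatrix}.$$
By dominated convergence, its determinant tends to $\frac1{(1-\lambda)(1-\lambda^2)}$ as $k\to\infty$ in the first case, and to $1$ as $\lambda\to0$ in the second. So under our assumptions this matrix is invertible. From now on $\lambda$ and $k$ are fixed.

**Step 2: long homoclinic orbits.** Let $\varphi=\lim\lambda^{-n}q^n$ be the Koenigs function of $q$ on $D(0,R)$. Then $\varphi\circ q=\lambda\varphi$ and $\Phi\circ\varphi=\mathrm{id}$. In particular $\varphi(1)\ne0$.

Fix a disk $D'\Subset D(0,R)\setminus\{0\}$ centered at $1$. On $D'$ the iterates $q^m$ have no zero and tend uniformly to $0$. Near $1$, the polynomial $p$ is the ninth power of a local coordinate vanishing at $1$. Taking a ninth root of $q^m$, we obtain for large $m$ a holomorphic function $y_m$ on $D'$ with
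$$p\circ y_m=q^m,\qquad y_m\to1\ \text{uniformly}.$$
Put $\chi_m=\lambda^{-m-1}\varphi\circ y_m$. This function does not depend on $(\alpha,\beta)$. The functional equations give
$$\Phi(\lambda^i\chi_m)=q^i\quad(0\le i\le m),\qquad\Phi(\lambda^{m+1+i}\chi_m)=q^i\circ y_m\quad(i\ge0).\tag{7.4}$$
In particular $\Phi\circ\chi_m=\mathrm{id}$, so $\chi_m'(1)\ne0$. Since $\varphi\circ y_m$ converges uniformly to the nonzero constant $\varphi(1)$,
$$\chi_m'(1)/\chi_m(1)\longrightarrow0.\tag{7.5}$$

**Step 3: solving the equations.** By (7.4),
$$G\circ\chi_m=\chi_m\,e^{\Sigma_m},\qquad\text{where }\ \Sigma_m=\sum_{i=0}^m\log h\circ q^i+\Sigma\circ y_m.$$
So $Z_0=\chi_m(1)$ satisfies (7.3) whenever $(\alpha,\beta)$ is a zero of
$$E_m(\alpha,\beta)=\Big(\Sigma_m(1),\ \ \Sigma_m'(1)+\frac{\chi_m'(1)}{\chi_m(1)}\Big).$$

As $m\to\infty$, we have $\Sigma_m(z)\to\Sigma(z)+\Sigma(1)$, uniformly in $(z,\alpha,\beta)$. By (7.5), the maps $E_m$ therefore converge uniformly to
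$$E(\alpha,\beta)=(2\Sigma(1),\,\Sigma'(1)).$$
By Step 1, $E$ has a nondegenerate zero at $(0,0)$. So for large $m$, the map $E_m$ has exactly one zero $(\alpha_m,\beta_m)$ in a small fixed ball about $(0,0)$, and these zeros tend to $(0,0)$.

Suppose that $\lambda$ is real. Since $9$ is odd, $y_m$ can be chosen real on the real axis. Then $\chi_m(1)$ is real, and $E_m$ commutes with complex conjugation. By uniqueness, $(\alpha_m,\beta_m)$ is real. ∎

*Proof of Theorem B.* It remains to check that $L$ is attracting. Choose $R_0\ge1$ such that $|p(z)|\ge|z|^3$ for $|z|\ge R_0$. Near the point at infinity of $L$, a transverse coordinate is $t/z$. So the formula
$$\|\partial/\partial t\|=1/\max(R_0,|z|)$$
defines a continuous norm on the normal bundle of the whole projective line $L$. In this norm,
$$\|D^\perp P(z)\|=|\lambda h(z)|\,\frac{\max(R_0,|z|)}{\max(R_0,|p(z)|)}\le|\lambda|\big(1+R_0^2(|\alpha|+|\beta|)\big).$$
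The fixed point at the origin gives $\lambda(P,L)\ge|\lambda|$. Hence $\lambda(P_{\alpha,\beta},L)\to|\lambda|<1$ as $(\alpha,\beta)\to(0,0)$.

Take $(\alpha,\beta)=(\alpha_m,\beta_m)$ from Proposition 7.4, with $m$ large, so that $L$ is attracting. Proposition 7.2 gives infinitely many grand orbits of wandering Fatou components $\Omega_n$. Every orbit in $\Omega_n$ accumulates at $(0,1)\in L$, so $\Omega_n$ lies in the basin of $L$. If $\lambda$ is real, then $\Omega_n$ contains the real point $(\lambda^nZ_0,\lambda^nZ_0)$. ∎
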